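\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\curl}{curl}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Lp}[1]{\bigl\lVert\,#1\,\bigr\rVert_p}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
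\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The dynamo transition and the mean-field limit]{On the Almost Sure Dynamo Transition and the Breakdown of Mean-Field Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the induction equation in $\R^3$, with transport and stretching, driven by an isotropic velocity field which is white in time and has a finite range of dependence. We prove that its typical realizations undergo a single sharp transition, at a finite and positive magnetic Reynolds number. Below the threshold there is no dynamo, and the It\^o--Stratonovich diffusion limit holds with an algebraic rate. Above it, the field of a magnetic dipole grows exponentially with probability one, and the diffusion limit fails in probability for every nonzero localized datum. The almost sure growth rate of the dipole field is the exponent of the first moment, and all moments of order between $1$ and $5/4$ begin to grow at the same point.
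\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The object of this paper is the stochastic induction equation on $\R^3$,
\begin{equation}\label{eq:intro}
\begin{cases}
dB^\eps_t=\eta\Delta B^\eps_t\,dt+\sqrt{\eta_T}\,\curl\bigl(\circ\, dW_t(x/\eps)\times B^\eps_t\bigr),\\
\operatorname{div}B^\eps_t=0,\qquad B^\eps_0=b.
\end{cases}
\end{equation}
The velocity $W$ is Gaussian, incompressible, isotropic and mirror symmetric; see Section~\ref{ssec:noise}. We call $\Rm=\eta_T/\eta$ the magnetic Reynolds number. Mean-field electrodynamics \cite{KR,Mof} predicts that, as $\eps\to0$, the field approaches the solution of
\begin{equation}\label{eq:mean}
\partial_t\overline B_t=(\eta+\eta_T)\Delta\overline B_t,\qquad \overline B_0=b.
\end{equation}
The expectation of $B^\eps$ solves \eqref{eq:mean} exactly. The question is whether an individual realization follows it.

We show that there is a number $\Rm_c\in(0,\infty)$ with the following properties.
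\begin{itemize}
\item If $\Rm<\Rm_c$, then $B^\eps\to\overline B$ in probability in $C([0,T];H^{-5/2})$. For fixed $\eps$, the magnetic energy tends to zero in probability as $t\to\infty$.
\item If $\Rm>\Rm_c$ and $b\neq0$, then the norm of $B^\eps$ in the same space tends to infinity in probability, and no subsequence has a limit in law in any $C([0,T];H^{-s})$. For fixed $\eps$, a dipolar initial field grows exponentially almost surely.
\end{itemize}
The precise statements are Theorems~\ref{thm:dynamo} and~\ref{thm:limit}.

Limits of this type go back to Galeati \cite{Gal}. For vector fields in three dimensions the obstacle is the stretching term, see \cite{FL}. Butori, Flandoli and Luongo \cite{BFL}, whose paper is our starting point, controlled it in a thin domain when $\eta_T$ is less than about $0.46\,\eta$. They left the general treatment of stretching open, and expected the mean-field equations to be false in full generality. Butori and Luongo \cite{BL} then treated the three-dimensional torus, with noise on a Fourier shell and again with $\eta_T/\eta$ below a fixed constant. They suggested that some such restriction is structural. These works rest on second moments, as do Kazantsev's theory of the small-scale dynamo \cite{Kaz} and the analysis of rough velocities in \cite{BGM}; see \cite{BR} for moment growth in smooth random flows. Growth of a moment may be due to rare events, so it does not by itself determine what a typical realization does. Fast dynamos have recently been constructed with specially designed velocities, both random \cite{Row} and steady \cite{CSV}. Those results concern the limit $\Rm\to\infty$ and not the onset.

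The closest analogue of our result is the sharp phase transition for directed polymers proved by Junk and Lacoin \cite{JL}, building on Junk's work on fluctuations \cite{Junk}. From that literature we take the idea that a critical moment, there $1+2/d$, is found by balancing rare bursts of logarithmic duration against diffusion. We also take the use of hitting times to pass from moments to probabilities. The polymer proofs rely on positivity, which the induction equation lacks. Here it is replaced by symmetry and by the conservation of magnetic flux.

The paper is organized as follows. Section~\ref{sec:setting} contains the setting, the results and an outline of the argument. Section~\ref{sec:apriori} establishes the moment estimates. The two theorems are proved in Sections~\ref{sec:dynamo} and~\ref{sec:limit}. Appendix~\ref{app:A} supplies the lemma which makes the threshold finite, and Appendix~\ref{app:B} derives the alpha-term for helical noise in the whole subcritical range.

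\subsection{Comments on the physical motivation}\label{ssec:physics}
Cattaneo and Hughes \cite{CH} argued that the onset of the small-scale dynamo destroys the separation of scales on which mean-field theory is built; a more favourable assessment is given in \cite{BSS}. A related question is which moment of an intermittent field predicts the onset \cite{SP}. In our model the two thresholds coincide, and both are detected by the first moment.

The exponent $5/4$ has a simple heuristic origin. Measure lengths in correlation lengths and put $L=1/\eps$. A macroscopic region contains $L^5$ space-time cells. If local amplification by a factor $M$ has probability $M^{-p}$, the largest burst has size $L^{5/p}$. Since the noise term is a curl, a burst of size $M$ changes the field at scale $L$ by $ML^{-4}$. Bursts are therefore harmless when $p>5/4$. For $p<5/4$ they regenerate the large-scale field which feeds them. This feedback is a rare-event counterpart of the fluctuating alpha-effect of Kraichnan \cite{Kra} and of Vishniac and Brandenburg \cite{VB}.

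\section{Functional Setting and Main Results}\label{sec:setting}
\subsection{Notation}
We write $\norm{f}$ for the norm of $L^2(\R^3)$ and $\norm{Y}_p$ for that of $L^p(\Omega)$. We set
\[
\jb x=(1+|x|^2)^{1/2},\qquad \norm{f}_*=\norm{\jb x^{-4}f},\qquad \hat f(k)=\int e^{-ik\cdot x}f(x)\,dx.
\]
The ball of centre $x$ and radius $r$ is $D(x,r)$, and $D_r=D(0,r)$. The constants $c,C>0$ may change from line to line. They may depend on the noise, on $p$ and on fixed auxiliary functions, but not on $t$ or $\eps$. When $t\ge2$ we absorb constant factors into powers $t^C$.

\subsection{Preliminaries}
We use the following classical facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The Burkholder--Davis--Gundy (BDG) inequalities hold in Hilbert spaces for every positive exponent. The upper bound also holds for the supremum of a stochastic convolution with a contraction semigroup \cite{HS}. If two continuous increasing adapted processes start at zero and satisfy $\E Y_\tau\le\E Y'_\tau$ for all bounded stopping times, then $\E Y_t^r\le C_r\E (Y'_t)^r$ for $0<r\le1$ (Lenglart's inequality, \cite[Section IV.4]{RY}).
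\item\label{T2} Let $\mathsf T_z$ multiply the $n$-th Wiener chaos by $z^n$. For $z\in[0,1]$ it is a contraction of $L^p(\Omega)$, $p\ge1$. If $1<p\le r$ and $z^2(r-1)\le p-1$, then $\norm{\mathsf T_zY}_r\le\norm{Y}_p$ \cite[Chapters 4--5]{Jan}. For $1<p<\infty$, every point of $(0,1)$ has a complex neighbourhood on which $\mathsf T_z$ is uniformly bounded on $L^p(\Omega)$. This is the analyticity of the Ornstein--Uhlenbeck semigroup \cite[Chapter III]{Ste}.
\item\label{T3} If $F\not\equiv0$ is real analytic on $\R^3$ and $K<\infty$, then $|\{k\in D_K:|F(k)|<\delta\}|\le C\delta^c$ for all $\delta>0$. This follows from the Weierstrass preparation theorem.
\end{enumerate}

\subsection{Description of the Stochastic System}\label{ssec:noise}
The following assumption is in force throughout.
\begin{hypothesis}
$W_t=\curl(\varrho*\xi_t)$, where $\xi$ is a cylindrical Wiener process on $L^2(\R^3;\R^3)$, and $\varrho\in C_c^\infty(D_1)$ is real and radial, with $\norm{\nabla\varrho}^2=3$.
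\end{hypothesis}
The law of $W$ is invariant under all isometries of $\R^3$. Its spectrum is $q(k)=|k|^2\hat\varrho(k)^2$ times the projection on $k^\perp$. Expanding $\xi$ in a basis gives $W=\sum_jw_j\beta^j$ with independent Brownian motions $\beta^j$, and
\begin{equation}\label{eq:cov}
\sum_jw_j\otimes w_j=2I,\qquad \sum_jw_j\otimes\nabla w_j=0,\qquad \sum_j\Bigl|\int w_j\cdot v\Bigr|^2=\norm{\varrho*\curl v}^2\le C\norm v^2.
\end{equation}
Put
\[
\LL_jf=f\cdot\nabla w_j-w_j\cdot\nabla f,\qquad \tilde\LL_jA=w_j\times\curl A-\nabla(w_j\cdot A).
\]
Both operators have principal part $-w_j\cdot\nabla$. They satisfy $\LL_j\curl=\curl\tilde\LL_j$, and $\LL_jf=\curl(w_j\times f)$ if $f$ is divergence free. The It\^o--Stratonovich corrector is $\frac12\sum_j\LL_j^2=\Delta$: the first order terms vanish by \eqref{eq:cov}, and those of order zero by homogeneity and incompressibility.

Choose the unit of time so that $\eta+\eta_T=1$, and let $\sigma=\sqrt{\eta_T}$. Then $\sigma^2=\Rm/(1+\Rm)\in(0,1)$. For $\eps=1$, equation \eqref{eq:intro} becomes
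\begin{equation}\label{eq:ito}
dB_t=\Delta B_t\,dt+\sigma\sum_j\LL_jB_t\,d\beta^j_t.
\end{equation}
Its well-posedness is recalled in Lemma~\ref{lem:energy}. We denote its solution operator from time $s$ to time $t$ by $S_{s,t}$, and put $S_t=S_{0,t}$. The operator $\tilde S_t$ is defined likewise with $\tilde\LL_j$, so that $S_t\curl=\curl\tilde S_t$. By Brownian scaling we may take
\begin{equation}\label{eq:scaling}
B^\eps_t(x)=B_{L^2t}(Lx),\qquad B_0=b(\cdot/L),\qquad L=1/\eps.
\end{equation}

For $U\subset\R^3$, let $S_t^U$ be the solution operator of the It\^o equation \eqref{eq:ito} with $W$ replaced by $W^U=\curl(\varrho*(\mathbf 1_U\xi))$. Let $S_t^{(z)}$ be the one with $\sigma$ replaced by $z\in\C$, $|z|\le\sigma$. Iterating the mild formulation identifies the Wiener chaos components of the solutions, and shows that
\begin{equation}\label{eq:chaos}
S_t^Uf=\E\bigl[S_tf\,\big|\,\mathbf 1_U\xi\bigr],\qquad S_t^{(z)}f=\mathsf T_{z/\sigma}S_tf.
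\end{equation}

\subsection{Main Results}
We impose on the initial field the decay which is customary in dynamo theory \cite{Mof}.
\begin{definition}
A \emph{seed} is a divergence free field $b$ with $|b(x)|\le C\jb x^{-3}$. It is \emph{dipolar} if, outside a ball, it is $C^1$ and satisfies $|b(x)|\ge c|x|^{-3}$ and $|\nabla b(x)|\le C|x|^{-4}$.
\end{definition}
The Biot--Savart field of a smooth, compactly supported, divergence free current with nonzero magnetic moment is dipolar. The moment exponents are defined through the uniform initial field $e_3=(0,0,1)$:
\begin{equation}\label{eq:gamma}
\gamma(p)=\gamma(p,\sigma)=\lim_{t\to\infty}\frac1t\log\norm{(S_te_3)(0)}_p,\qquad 1\le p\le2.
\end{equation}

\begin{theorem}\label{thm:dynamo}
The limit \eqref{eq:gamma} exists, is nonnegative, and is nondecreasing in $p$ and in $\sigma$. Moreover:
\begin{enumerate}[label=\roman*)]
\item For every seed, $\limsup_{t\to\infty}t^{-1}\log\norm{S_tb}\le\gamma(1,\sigma)$ almost surely. For every dipolar seed,
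\[
\lim_{t\to\infty}\frac1t\log\norm{S_tb}=\gamma(1,\sigma)\qquad\text{almost surely.}
\]
\item There is $\sigma_c\in(0,1)$ such that, for every $p\in[1,5/4]$, one has $\gamma(p,\sigma)>0$ if and only if $\sigma>\sigma_c$.
\end{enumerate}
\end{theorem}
The critical Reynolds number of Section~\ref{sec:intro} is $\Rm_c=\sigma_c^2/(1-\sigma_c^2)$.

\begin{theorem}\label{thm:limit}
Let $b$ be a seed and $T>0$.
\begin{enumerate}[label=\roman*)]
\item Let $\sigma<\sigma_c$, and let $p\in(5/4,2]$ satisfy $p<1+\sigma_c^2/(4\sigma^2)$. Then, for $\eps\le1/2$,
\[
\Lp{\sup_{t\le T}\norm{B^\eps_t-\overline B_t}_{H^{-5/2}}}\le C\eps^{4-5/p}|\log\eps|^{1/2}.
\]
In addition, $\E\norm{S_tb}^p\to0$ as $t\to\infty$.
\item Let $\sigma>\sigma_c$ and $b\ne0$. Then, as $\eps\to0$,
\[
\sup_{t\le\eps^{1/4}}\norm{B^\eps_t}_{H^{-5/2}}\longrightarrow\infty\qquad\text{in probability.}
\]
For every $s\ge0$ there is $c>0$ such that $\PP(\sup_{t\le\eps^{1/4}}\norm{B^\eps_t-b}_{H^{-s}}\ge c)\to1$. In particular, no sequence $B^{\eps_n}$ with $\eps_n\to0$ is tight in $C([0,T];H^{-s})$.
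\end{enumerate}
\end{theorem}

\begin{remark}
Three questions are not settled here. The first is the diffusion limit exactly at $\sigma_c$. The second is almost sure growth for compactly supported seeds: the lower bound in Theorem~\ref{thm:dynamo}\,i) uses the dipole tail, although Theorem~\ref{thm:limit}\,ii) does not. The third is whether Kazantsev's threshold, where $\gamma(2)$ becomes positive, is strictly below $\sigma_c$. It is at most $\sigma_c$, and our proofs do not require the second moment to be bounded.
\end{remark}

\subsection{Strategy of the Proof}
For $p\ge1$, an $L^p(\Omega)$ norm of the solution is a seminorm of the initial datum. We may therefore average the datum over isometries, or integrate out part of the noise. These operations steer the output of one time interval into the best input for the next, at polynomial cost. It follows that each moment grows either exponentially or at most polynomially (Proposition~\ref{prop:dich}).

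The central step is that growth of a moment of order $p<5/4$ forces growth of the first moment (Proposition~\ref{prop:gap}). We test the solution against a bounded functional of the noise which records the sign of the electromotive force of a rare burst. This produces a large effective alpha-term. Mirror symmetry ensures that waiting for the burst does not damp the large-scale field.

Below $\sigma_c$, hypercontractivity then gives polynomial bounds for some $p>5/4$. For such $p$ the Duhamel operator is bounded globally in time. A three-circles argument in the complex parameter $\sigma$ upgrades the polynomial bounds to uniform ones. Above $\sigma_c$, a surviving mean field produces bursts, and the spectral energy balance shows that these cannot stay hidden at small scales.

\section{A Priori Estimates}\label{sec:apriori}
In this section $p\in[1,2]$ and $t\ge2$.

\begin{lemma}\label{lem:energy}
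Let $|z|\le\bar\sigma<1$ and $m\in\Z$. Let $\theta$ be one of the weights $1$, $\jb\cdot^{-4}$, $e^{\pm\jb{\cdot-y}}$. Whenever the right side below is finite, the equation $dF=\Delta F\,ds+\sum_j(z\LL_jF+g_j)\,d\beta^j$ has a unique solution with $\theta F\in L^2(0,t;H^{m+1})$ almost surely, and
\[
\E\sup_{s\le t}\norm{\theta F_s}_{H^m}^2+\E\int_0^t\norm{\theta F_s}_{H^{m+1}}^2ds\le e^{Ct}\Bigl(\norm{\theta F_0}^2_{H^m}+\E\int_0^t\sum_j\norm{\theta g_j}_{H^m}^2ds\Bigr).
\]
The same holds with $\tilde\LL_j$ in place of $\LL_j$, and with $W^U$ in place of $W$, uniformly in $U$.
\end{lemma}
\begin{proof}
The field $\theta F$ solves a system with the same scalar principal part. Its coefficients have bounded derivatives of all orders, in $\ell^2$ with respect to $j$. The system is superparabolic, because $\frac12|z|^2\sum_j(w_j\cdot k)^2\le\bar\sigma^2|k|^2$. The estimate follows from It\^o's formula for $\norm{\theta F}_{H^m}^2$ and the inequalities of Gronwall and BDG, as in the variational theory \cite[Chapters 3--4]{RL}.
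\end{proof}

Let $G_s(x,y)$ be the kernel of any of these solution operators. Apply the lemma to the derivatives of $\delta_y$, with $\theta=e^{\jb{\cdot-y}}$, on successive short intervals, gaining one derivative on each. By Sobolev embedding $G_s$ is smooth, and for $s\ge1$ and $|\alpha|,|\alpha'|\le1$,
\begin{equation}\label{eq:kernel}
\Bigl\lVert\,\sup_{s\le s'\le s+1}\ \sup_{x'\in D(x,2)}|\partial_x^\alpha\partial_y^{\alpha'}G_{s'}(x',y)|\,\Bigr\rVert_2\le e^{Cs-|x-y|}.
\end{equation}
By independence and Minkowski's inequality, a solution which has no source after time $n$ satisfies
\begin{equation}\label{eq:smooth}
\Lp{\sup_{n+1\le s\le n+2}\norm{F_s}_{L^2(D(x,2))}}\le C\int e^{-|x-y|}\norm{F_n(y)}_p\,dy.
\end{equation}

Let $H_s(x,y)$ be the kernel of $S_s\curl$. By homogeneity $\norm{H_s(x,y)}_p=h_s(x-y)$ for some function $h_s$. Our basic quantity is
\[
a(s)=a_p(s)=1+\sup_{1\le s'\le s}\int h_{s'}(x)\,dx\le e^{Cs},\qquad s\ge1.
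\]
We have two factorizations into independent operators, $S_s\curl=S_{s-1,s}(S_{s-1}\curl)=(S_{1,s}\curl)\tilde S_1$. Together with \eqref{eq:kernel} they give, for $2\le s\le t$,
\begin{equation}\label{eq:LY}
\sup h_s+\int\bigl(\norm{\nabla_xH_s(x,0)}_p+\norm{\nabla_yH_s(x,0)}_p\bigr)dx\le Ca(t),\qquad \int|x|h_s(x)\,dx\le Ct^2a(t).
\end{equation}
For the last bound we used \eqref{eq:kernel} on $|x|>t^2$.

\begin{lemma}\label{lem:upper}
Let $f$ be divergence free, $1\le s\le t$, $r\ge t^2$ and $U\subset\R^3$. Then
\begin{gather}
\norm{S_sf(0)}_p\le Ct^2a(s)\norm f_{L^2(D_{t^2})}+Ce^{-t^2/2}\norm f_*\le t^Ca(t)\norm f_*,\label{eq:up1}\\
\Lp{\norm{S^U_\cdot f}_{L^2([0,t]\times D_{2t^2})}}\le t^Ca(t)\norm f_*,\label{eq:up2}\\
\E\sup_{s'\le t}\norm{S_{s'}f-S_{s'}^{D_r}f}^2_{L^2(D_{r/2})}\le Ce^{-r/2}\norm f_*^2.\label{eq:loc}
\end{gather}
\end{lemma}
\begin{proof}
Write $f=\curl A$ with $A(y)=\int_0^1\lambda f(\lambda y)\times y\,d\lambda$. Then $\norm A_{L^2(D_R)}\le2R\norm f_{L^2(D_R)}$ for every $R$, and $\norm{S_sf(0)}_p\le\int h_s(-y)|A(y)|\,dy$. Using $\norm{h_s}\le Ca(s)$ on $D_{t^2}$ and \eqref{eq:kernel} outside it, we get \eqref{eq:up1}.

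By \eqref{eq:chaos} and Jensen's inequality, $\norm{S_n^Uf(y)}_p\le t^Ca(t)\jb y^4\norm f_*$ for $1\le n\le t$. Insert this in \eqref{eq:smooth} and sum over $t^C$ unit cells. Times up to $2$ are covered by Lemma~\ref{lem:energy}. This proves \eqref{eq:up2}.

The difference in \eqref{eq:loc} solves \eqref{eq:ito} with zero datum and the source $\sigma\curl(dW^{D_r^c}\times S^{D_r}f)$, which vanishes on $D_{r-1}$. Apply Lemma~\ref{lem:energy} to the difference with $\theta=e^{-\jb\cdot}$, and to $S^{D_r}f$ with $\theta=\jb\cdot^{-4}$. The left side of \eqref{eq:loc} is then at most $e^{Ct}e^{r}r^8e^{-2r}\norm f_*^2$.
\end{proof}

The rate at which the noise feeds the mode $k$ is $\Gamma_k(f)=\sum_j|\widehat{\LL_jf}(k)|^2$. The next computation is the one behind Kazantsev's spectral equation \cite{Kaz}.

\begin{lemma}\label{lem:Gamma}
For divergence free $f\in L^2$,
\begin{equation}\label{eq:Gamma}
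c\int\hat\varrho(k'-k)^2|k\times k'|^2|\hat f(k')|^2dk'\le\Gamma_k(f)\le C|k|^2\int q(k'-k)|\hat f(k')|^2dk',
\end{equation}
with absolute constants. Let $B_s=S_sf$, let $\tau$ be a bounded stopping time, and put $\mathsf e(k)=\E\int_0^\tau|\hat B_s(k)|^2ds$. Then, for almost every $k$,
\begin{equation}\label{eq:balance}
\E|\hat B_\tau(k)|^2+2|k|^2\mathsf e(k)=|\hat f(k)|^2+\sigma^2\,\E\int_0^\tau\Gamma_k(B_s)\,ds.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:cov},
\[
\Gamma_k(f)=\frac{|k|^2}{(2\pi)^3}\int\hat\varrho(k'-k)^2\sum_e\bigl|(k'-k)\times(\hat f(k')\times e)\bigr|^2dk',
\]
where $e$ runs over any orthonormal basis of $k^\perp$. The upper bound follows. For $v=\hat f(k')\perp k'$, the double product equals $(k'\cdot e)v+(k\cdot v)e$. Let $n$ be a unit normal to $k$ and $k'$. Take the basis $n$, $n\times k/|k|$, and write $v=v_1\,n\times k'/|k'|+v_2\,n$. The sum over $e$ becomes
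\[
\frac{|k\times k'|^2}{|k|^2|k'|^2}\Bigl((|k|^2+|k'-k|^2)|v_1|^2+|k'|^2|v_2|^2\Bigr)\ge\frac{|k\times k'|^2}{2|k|^2}|v|^2.
\]
Finally, \eqref{eq:balance} is It\^o's formula for $\int w(k)|\hat B_s(k)|^2dk$, with $w$ bounded and arbitrary.
\end{proof}

We now show that the amplification $a(t)$ can be reached from any input. For a random field put $\tn f=\int\norm{f(x)}_p\,dx$. Fix a radial $\phi$ with $\hat\phi\in C_c^\infty(D_1)$ and $\hat\phi(0)=1$. Let $P$ be the convolution with $\phi_K=K^3\phi(K\cdot)$.

\begin{lemma}\label{lem:lower}
There are constants $K$ and $a_0$ with the following property. If $a(t)\ge a_0$, there exist $s\in[2,t]$ and $\Sigma\subset D_K$, with $|\Sigma|\ge t^{-C}$, such that:
\begin{enumerate}[label=\roman*)]
\item If $k\in\Sigma$, and $f\in L^1\cap L^2$ is a divergence free random field independent of $S_s$, then
\[
\tn{PS_sf}\ge t^{-C}a(t)\norm{\hat f(k)}_p.
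\]
\item Let $g=\curl A\ne0$ be deterministic, with $|A|+|g|\le Ce^{-|x|}$, and let $u=S_sg$. There is $C_g$, independent of $t$, such that
\[
\Lp{\norm{\hat u}_{L^2(D_K\setminus Z)}}\ge t^{-C_g}a(t)\qquad\text{whenever }|Z|\le t^{-C_g}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We shall repeatedly use the following observation on functions $v\ge0$:
\begin{equation}\label{eq:pigeon}
\int v\ge t^{-C}a(t)\ \text{ and }\ \int|x|v\le t^Ca(t)\quad\Longrightarrow\quad \sup v\ge t^{-C'}a(t).
\end{equation}
Take $a_0=4a(2)$ and choose $s\le t$ with $\int h_s\ge a(t)/2$. Then $s\ge2$. Let $H'$ be the kernel of $PS_s\curl P$. By \eqref{eq:LY}, $\tn{H'(\cdot,0)-H_s(\cdot,0)}\le Ca(t)/K$. Fix $K$ so that this is at most $a(t)/4$. Then \eqref{eq:LY} and \eqref{eq:pigeon} give a point $x$ with $\norm{H'(x,0)}_p\ge t^{-C}a(t)$.

For $v\in\C^3$ orthogonal to $k$, let $N_k(v)=\norm{PS_s(ve^{ik\cdot x})(0)}_p$ and $n(k)=\sup_{|v|=1}N_k(v)$. By homogeneity, the point of evaluation is irrelevant. Expanding $\phi_K$ in plane waves gives
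\[
\int_{D_K}|k|\,n(k)\,dk\ge t^{-C}a(t).
\]
On the other hand $|k|n(k)\le Ca(t)$, since $ve^{ik\cdot x}$ has a vector potential of modulus $|v|/|k|$. Hence $n(k)\ge t^{-C}a(t)$ on a set $\Sigma\subset D_K$ of measure at least $t^{-C}$.

The seminorm $N_k$ is invariant under the rotations and reflections fixing $k$. In a real orthonormal basis of $k^\perp$, the reflections isolate each coordinate of $v$, and a rotation exchanges the two coordinate axes. Therefore $N_k(v)\ge\frac12n(k)|v|$. For deterministic $f$ we have $\int e^{ik\cdot y}f(x-y)\,dy=\hat f(k)e^{ik\cdot x}$, so that
\[
\tfrac12n(k)|\hat f(k)|\le\int\norm{PS_s(f(\cdot-y))(0)}_p\,dy=\tn{PS_sf}.
\]
For random $f$, condition on $f$ and use Minkowski's inequality. This proves i).

Since $\hat g$ is real analytic, \ref{T3} gives $k\in\Sigma$ with $|\hat g(k)|\ge t^{-C}$. Thus $\tn{Pu}\ge t^{-C}a(t)$. Moreover $\norm{u(x)}_p\le h_s*|A|(x)$, so \eqref{eq:pigeon} gives a point with $\norm{Pu(x)}_p\ge t^{-C}a(t)$. Now
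\[
|Pu(x)|\le C\norm{\hat u}_{L^2(D_K\setminus Z)}+C|Z|\,\norm u_{L^1},\qquad \Lp{\norm u_{L^1}}\le\tn u\le Ca(t),
\]
and ii) follows.
\end{proof}

\begin{proposition}\label{prop:dich}
The limit \eqref{eq:gamma} exists and equals $\lim t^{-1}\log a_p(t)$. Moreover
\begin{equation}\label{eq:dich}
a_p(t)\le t^Ce^{\gamma(p)t},
\end{equation}
with $C$ locally uniform in $\sigma\in(0,1)$. For every nonzero $\chi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:chi}
\norm{\chi*S_te_3(0)}_p=e^{\gamma(p)t+o(t)}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1.} We claim that, for $t,t'\ge2$ and $T=t+t'$,
\begin{equation}\label{eq:super}
a(T+1)\ge T^{-C}a(t)a(t').
\end{equation}
We may assume that $T$ is large and that $a(t),a(t')\ge a_0$. Fix $g=\curl A\neq0$ with $A\in C_c^\infty$. Let $s$ and $u=S_sg$ be given by Lemma~\ref{lem:lower} for $t$, and let $s'$ and $\Sigma'$ be given by it for $t'$. Pick $k\in\Sigma'$ with $|k|\ge T^{-C}$, and put $Y=\widehat{S_{s+1}g}(k)$. Part i) yields
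\begin{equation}\label{eq:chain}
Ca(T+1)\ge\tn{PS_{s+1+s'}g}\ge T^{-C}a(t')\norm Y_p.
\end{equation}
Write $\E_s$ for the conditional expectation given the noise up to time $s$. Let $Y_1$ be the first chaos component of $Y$ with respect to the noise on $[s,s+1]$. By \eqref{eq:Gamma},
\[
V^2:=\E_s|Y_1|^2=\sigma^2\int_0^1e^{-2(1-r)|k|^2}\Gamma_k(e^{r\Delta}u)\,dr\ge T^{-C}\norm{\hat u}^2_{L^2(D_K\setminus Z)}.
\]
Here $Z$ is the set of $k'\in D_K$ where $|\hat\varrho(k'-k)|$ or $|k\times k'|$ is less than $T^{-C_1}$. By \ref{T3}, we can fix $C_1$ so that $|Z|\le t^{-C_g}$. Part ii) then gives $\norm V_p\ge T^{-C}a(t)$.

Conditionally, $Y_1/V$ is a centred Gaussian vector with second moment one. Truncating it at level $T$,
\[
V=\E_s[Y\cdot\overline{Y_1}/V]\le T\,\E_s|Y|+Ce^{-cT^2}(\E_s|Y|^2)^{1/2}.
\]
Since $\norm Y_2\le e^{CT}$ by \eqref{eq:kernel}, we obtain $\norm Y_p\ge T^{-C}a(t)$. With \eqref{eq:chain} this proves \eqref{eq:super}. All constants so far are locally uniform in $\sigma$.

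\emph{Step 2.} The nondecreasing function $v(t)=\log a(t-1)$ satisfies $v(t+t')\ge v(t)+v(t')-C\log(t+t')$ for $t,t'\ge3$. We argue as in \cite{Ham}. Split an integer $n$ repeatedly into nearly equal halves. There are $O(n2^{-j})$ splittings of numbers of size about $2^j$, so $v(nt)\ge nv(t)-Cn\log t$. Hence
\[
\liminf_{T\to\infty}\frac{v(T)}T\ge\frac{v(t)-C\log t}{t}.
\]
It follows that $\gamma:=\lim t^{-1}\log a(t)$ exists and that $a(t)\le t^Ce^{\gamma t}$.

\emph{Step 3.} Let $m(t)=\norm{\chi*S_te_3(0)}_p$. By \eqref{eq:up1}, $m(t)\le C\norm{S_te_3(0)}_p\le t^Ca(t)$. Integrating out the noise on an initial time interval shows that $m$ is nondecreasing.

For the lower bound, let $\zeta$ be a bounded centred functional of the noise in $[0,\frac12]\times D_1$. By \eqref{eq:chaos},
\[
g:=\E[\zeta S_1e_3]=\curl A,\qquad A=\sigma\,\E\Bigl[\zeta\int_0^{1/2}e^{(1-r)\Delta}(dW_r^{D_1}\times S_r^{D_1}e_3)\Bigr],
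\]
and both $A$ and $g$ have Gaussian decay. We can choose $\zeta$ so that $g\ne0$, because the first chaos $\int_0^{1/2}e^{(1-r)\Delta}\partial_3\,dW_r^{D_1}$ is not zero. Then $\chi*g\ne0$, so $m(1)>0$. This settles the case in which $a$ is bounded.

Otherwise apply Lemma~\ref{lem:lower}\,ii) with $Z=D_K\cap\{|\hat\chi|<t^{-C}\}$. Since $|\hat\chi\hat u|\le\norm{\chi*u}_{L^1}$, we get $\tn{\chi*u}\ge t^{-C}a(t)$. By \eqref{eq:pigeon}, $\norm{\chi*u(x)}_p\ge t^{-C}a(t)$ at some point $x$. But $\chi*u(x)$ has the law of the conditional expectation of $\zeta\,\chi*S_{s+1}e_3(x)$ given the noise after time $1$. Therefore $m(t+1)\ge t^{-C}a(t)$.
\end{proof}

The exponent $\gamma(p,\sigma)$ is nonnegative and nondecreasing in $p$. It is nondecreasing in $\sigma$ by \eqref{eq:chaos} and \ref{T2}. By H\"older's inequality $p\gamma(p)$ is convex. Together with monotonicity, this shows that $\gamma$ is continuous in $p\in[1,2)$.

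\section{Proof of Theorem~\ref{thm:dynamo}}\label{sec:dynamo}
We begin with an elementary remark. Let $p<2$, $\gamma\ge0$, and let $Y=Y_t\ge0$ satisfy $\norm Y_p\ge e^{\gamma t-o(t)}$ and $\norm Y_2\le e^{Ct}$. Then there is $M\le e^{C't}$ with
\begin{equation}\label{eq:level}
M^p\,\PP(M\le Y<2M)\ge e^{p\gamma t-o(t)}.
\end{equation}
Indeed, values outside $[e^{-t},e^{C't}]$ contribute at most $2e^{-t}$ to $\E Y^p$, and only $O(t)$ dyadic levels remain.

\begin{proof}[Proof of Theorem~\ref{thm:dynamo}\,i)]
Let $B_t=S_tb$. A seed satisfies $\norm{b(y+\cdot)}_*\le C\jb y^{-3}$. By \eqref{eq:up1}, \eqref{eq:smooth} and the inclusion $\ell^p\subset\ell^2$, for $1<p\le2$ we have
\begin{equation}\label{eq:seed}
\E\sup_{n+1\le t\le n+2}\norm{B_t}^p\le n^Ca_p(n)^p\sum_{x\in\Z^3}\jb x^{-3p}=e^{p\gamma(p)n+o(n)}.
\end{equation}
The upper bound follows from the Borel--Cantelli lemma, on letting $p\downarrow1$.

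Now let $b$ be dipolar, $\gamma=\gamma(1)$ and $\delta>0$. Fix a nonzero radial $\chi\in C_c^\infty(D_1)$, and put $Y=|\chi*S_ne_3(0)|$. By \eqref{eq:chi} and \eqref{eq:level}, there is $M$ such that $\varpi=\PP(Y\ge M)$ satisfies $M\varpi\ge e^{\gamma n-o(n)}$. In particular $\varpi\ge e^{-Cn}$. Define $R$ by $R^3\varpi=e^{\delta n}$.

For $R\le|x|\le2R$ we have $|b(x)|\ge cR^{-3}$ and $\norm{b(x+\cdot)-b(x)}_*\le CR^{-4}$. Split $b$ into the constant field $b(x)$ and the remainder. Isotropy, \eqref{eq:up1} and Markov's inequality give, for large $n$,
\[
\PP\bigl(|\chi*B_n(x)|\ge cR^{-3}M\bigr)\ge\varpi-\frac{e^{\gamma n+o(n)}}{RM}\ge\frac\varpi2.
\]
Consider the points of $3n^2\Z^3$ in this annulus. There are at least $cR^3n^{-6}$ of them and at most $e^{Cn}$. By \eqref{eq:loc}, at each of them we may replace $B_n$ by $S_n^{D(x,n^2)}b$, with an error $O(e^{-cn^2})$ in $L^2(\Omega)$. The resulting variables are independent. Thus, outside an event of probability $Ce^{-cn^2}$, one of these points satisfies $|\chi*B_n(x)|\ge cR^{-3}M=ce^{-\delta n}M\varpi$. On that event $\norm{B_n}\ge e^{(\gamma-2\delta)n}$.

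By the strong Markov property and Lemma~\ref{lem:energy}, the probability that this last inequality holds while $\inf_{[n-1,n]}\norm{B_t}\le e^{(\gamma-3\delta)n}$ is at most $Ce^{-2\delta n}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proposition}\label{prop:gap}
If $\gamma(p)>0$ for some $p\in(1,5/4)$, then $\gamma(1)>0$.
\end{proposition}
\begin{proof}
Put $\gamma=\gamma(p)$ and $\nu=5-5/p\in(0,1)$. Throughout the proof $t\to\infty$.

\emph{Step 1: a burst with an alpha-effect.} Let $U=D_{t^2}$. For divergence free $f$ set
\[
\mathcal Ef=\sigma\int_0^te^{(t-s)\Delta}(dW_s^U\times S_s^Uf),\qquad\text{so that}\qquad S_t^Uf=e^{t\Delta}f+\curl\mathcal Ef.
\]
The field $W^U$ is supported in $D_{t^2+1}$. Hence BDG and \eqref{eq:up2} give
\begin{equation}\label{eq:emf}
\Lp{\norm{\jb x^4\mathcal Ef}}\le e^{\gamma t+o(t)}\norm f_*.
\end{equation}
Define a random matrix by $\mathcal Me=\int\mathcal Ee\,dx$ for constant fields $e$. The entry $\mathcal M_{33}$ is the final value of a martingale with quadratic variation
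\[
\sigma^2\int_0^t\norm{\partial_3\varrho*S_s^Ue_3}^2_{L^2(U)}\,ds.
\]
Restrict this integral to $[t-1,t]\times D_1$. Then BDG, H\"older's inequality, \eqref{eq:loc} and \eqref{eq:chi} show that $\norm{\mathcal M_{33}}_p\ge e^{\gamma t-o(t)}$. Also $\norm{\mathcal M_{33}}_2\le e^{Ct}$.

Let $M$ be given by \eqref{eq:level} for $Y=|\mathcal M_{33}|$, and let $\varpi=\PP(M\le Y<2M)$. Define
\[
L=M^{p/5},\qquad \zeta=\frac{\operatorname{sgn}\mathcal M_{33}}{M^p\varpi}\,\mathbf 1_{\{M\le Y<2M\}},\qquad \mathsf A=\E[\zeta\mathcal M].
\]
We have $e^{ct}\le L\le e^{Ct}$, so that $e^{o(t)}=L^{o(1)}$. Moreover
\[
|\zeta|\le1,\qquad\E|\zeta|=L^{-5},\qquad \mathsf A_{33}\ge L^{-\nu},\qquad \norm\zeta_{p/(p-1)}=M^{-p}\varpi^{-1/p}\le L^{-\nu}e^{-\gamma t+o(t)}.
\]
By \eqref{eq:emf} and H\"older's inequality,
\begin{equation}\label{eq:tilt}
\norm{\jb x^4\,\E[\zeta\mathcal Ef]}+\norm{\jb x^4\,\E[|\zeta|\mathcal Ef]}\le L^{-\nu+o(1)}\norm f_*.
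\end{equation}
The reflection $\xi(x)\mapsto\xi(-x)$ preserves the law of the noise. It changes $W^U(x)$ into $-W^U(-x)$ and $S_s^Ue(x)$ into $S_s^Ue(-x)$, and hence $\mathcal M$ into $-\mathcal M$. Consequently
\begin{equation}\label{eq:mirror}
\E\zeta=0,\qquad\E[|\zeta|\mathcal M]=0.
\end{equation}

\emph{Step 2: many possible locations.} Fix a nonzero $\chi\in C_c^\infty(D_1;[0,1])$ and put $\chi_L=\chi(\cdot/L)$. Let $\zeta_x$ and $\mathcal E_x$ be the translates of $\zeta$ and $\mathcal E$ to the ball $U_x=D(x,t^2)$. The weights
\[
\omega_x=1-\chi_L(x)\bigl(|\zeta_x|-L^{-5}\bigr)
\]
are nonnegative and have mean one. Let $\ell=4t^2$, and let $\Lambda=(x_0+\ell\Z^3)\cap D_L$. Define $\Theta$ and $\Theta'$ as the averages over $x_0\in[0,\ell]^3$ of
\[
\prod_{x\in\Lambda}\omega_x\qquad\text{and}\qquad\sum_{x\in\Lambda}\chi_L(x)\zeta_x\prod_{y\in\Lambda\setminus\{x\}}\omega_y,
\]
respectively. Expanding $\prod_x(\omega_x+\chi_L(x)|\zeta_x|)$ shows that
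\begin{equation}\label{eq:weights}
\Theta+|\Theta'|\le e^{CL^{-2}}.
\end{equation}

Different balls hardly interact. Indeed, let $u^x_s=S_s^{U_x}f-e^{s\Delta}f$ and $V=\bigcup_{x\in\Lambda}U_x$. Then $S_s^Vf-e^{s\Delta}f-\sum_xu_s^x$ solves the equation driven by $W^V$, with zero datum and the source $\sigma\sum_{y\ne x}\curl(dW^{U_y}\times u^x)$. Each $u^x$ solves the heat equation with a noise term supported in $D(x,t^2+1)$. Lemma~\ref{lem:energy}, with $z=0$ and $\theta=e^{\jb{\cdot-x}}$, gives
\[
\E\int_0^t\norm{u_s^x}^2_{H^1(D(y,t^2+1))}\,ds\le e^{Ct-4t^2}\norm f^2\qquad(y\in\Lambda\setminus\{x\}).
\]
There are at most $e^{Ct}$ pairs $(x,y)$. Therefore
\[
S_t^Vf=e^{t\Delta}f+\sum_{x\in\Lambda}\curl\mathcal E_xf+O(e^{-t^2}\norm f)\qquad\text{in }L^2(\Omega;L^2).
\]
Use now \eqref{eq:chaos}, the independence of the balls, and $\E\zeta_x=0$, $\E\mathcal E_x=0$. Up to errors $O(e^{-t^2}\norm f)$ in $L^2$, we obtain
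\begin{equation}\label{eq:slab}
\E[\Theta S_t]f=e^{t\Delta}f-\ell^{-3}\curl\mathcal F_{|\zeta|}f,\qquad \E[\Theta'S_t]f=\ell^{-3}\curl\mathcal F_\zeta f,
\end{equation}
where $\mathcal F_\zeta f=\int\chi_L(x)\,\E[\zeta_x\mathcal E_xf]\,dx$, and $\mathcal F_{|\zeta|}$ is defined likewise.

Let $\norm f_{(L)}=\norm f+L\norm{\nabla f}$. We claim that
\begin{equation}\label{eq:homog}
\norm{\mathcal F_\zeta f-\chi_L\mathsf Af}+\norm{\mathcal F_{|\zeta|}f}\le L^{-\nu-1+o(1)}\norm f_{(L)}.
\end{equation}
In the term indexed by $x$, split $f$ into the constant field $f(x)$ and the remainder. The remainders contribute at most $L^{-\nu+o(1)}\norm{\nabla f}$. This follows from \eqref{eq:tilt} and the two elementary inequalities
\[
\Bigl\lVert\int v_x(\cdot-x)\,dx\Bigr\rVert^2\le C\int\norm{\jb\cdot^4v_x}^2dx,\qquad \int\norm{f(x+\cdot)-f(x)}_*^2\,dx\le C\norm{\nabla f}^2.
\]
The constant fields contribute $\kappa*(\chi_Lf)$, where the matrix kernel $\kappa$ is given by $\kappa e=\E[\zeta\mathcal Ee]$. It has integral $\mathsf A$, and $\int|y||\kappa(y)|\,dy\le L^{-\nu+o(1)}$ by \eqref{eq:tilt}. So $\kappa*(\chi_Lf)$ differs from $\chi_L\mathsf Af$ by at most $L^{-\nu+o(1)}\norm{\nabla(\chi_Lf)}$. For $|\zeta|$ the corresponding kernel has integral zero, by \eqref{eq:mirror}. This proves \eqref{eq:homog}.

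\emph{Step 3: many possible times.} Let $N=\lfloor L^2/(2t)\rfloor$ and $\mathcal T=e^{t\Delta}\E[\Theta S_t]$. We take operator norms with respect to $\norm\cdot_{(L)}$, on divergence free fields. We have
\[
\mathcal T^n-e^{2nt\Delta}=\sum_{j<n}e^{(2j+1)t\Delta}\bigl(\E[\Theta S_t]-e^{t\Delta}\bigr)\mathcal T^{n-1-j}.
\]
Furthermore $\norm{e^{r\Delta}\curl v}_{(L)}\le C(r^{-1/2}+Lr^{-1})\norm v$, and the sum of these factors over $r=(2j+1)t\le L^2$ is $O(L\log L)$. By \eqref{eq:slab}, \eqref{eq:homog} and induction on $n$,
\begin{equation}\label{eq:wait}
\max_{n\le N}\norm{\mathcal T^n-e^{2nt\Delta}}\le L^{-\nu+o(1)}.
\end{equation}

Let $\Theta_n$ and $\Theta_n'$ be the copies of $\Theta$ and $\Theta'$ built from the noise on $[2nt,(2n+1)t]$. Put
\[
\Psi=\sum_{n<N}\Theta_0\cdots\Theta_{n-1}\Theta_n'.
\]
By \eqref{eq:weights} and telescoping, $|\Psi|\le e^{CNL^{-2}}\le C$. By independence,
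\[
\mathcal R:=\E[\Psi S_{2L^2}]=\sum_{n<N}e^{(2L^2-(2n+1)t)\Delta}\,\E[\Theta'S_t]\,\mathcal T^n.
\]
Pass to a sequence of times $t$ along which $\mathsf A/|\mathsf A|\to\mathsf A_\infty\ne0$. Conjugate $\mathcal R$ by the dilation $f\mapsto f(\cdot/L)$, and call the result $\mathcal R'$. By \eqref{eq:slab}, \eqref{eq:homog} and \eqref{eq:wait}, the sum is asymptotically a Riemann sum with mesh $2t/L^2$. Thus
\begin{equation}\label{eq:Rinf}
\frac{2t\ell^3}{L|\mathsf A|}\,\mathcal R'\longrightarrow\mathcal R_\infty,\qquad \mathcal R_\infty f=\int_0^1e^{(2-s)\Delta}\curl(\chi\mathsf A_\infty e^{s\Delta}f)\,ds,
\end{equation}
in operator norm on divergence free fields in $H^1$. Note that $L|\mathsf A|/(2t\ell^3)\ge L^{1-\nu-o(1)}$.

\emph{Step 4: iteration.} The operator $\mathcal R_\infty$ preserves the divergence free Schwartz fields. We claim that it cannot annihilate all the isometric images of such a field $f\neq0$. Suppose that it annihilates all translates of $f$. Then its Fourier kernel at $(k,k')$ annihilates $\hat f(k')$, and taking $k'=k$ gives $k\times\mathsf A_\infty\hat f(k)=0$. If this also holds for all rotations of $f$, then $u\times\mathsf A_\infty v=0$ for every pair of orthogonal vectors $u,v$. This forces $\mathsf A_\infty=0$, and the claim is proved.

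Fix $f=\curl A\neq0$ with $A\in C_c^\infty$, and fix $n$. By the claim, there are isometries $\iota_1,\dots,\iota_n$ with $\mathcal R_\infty\iota_n\cdots\mathcal R_\infty\iota_1f\neq0$. By the invariance of the noise, the corresponding product of the operators $\mathcal R$ equals $\E[\Psi_nS_{2nL^2}]$ followed by an isometry, for some $|\Psi_n|\le C^n$. Young's inequality gives
\[
\norm{\E[\Psi_nS_{2nL^2}]f(\cdot/L)}\le C^na_1(2nL^2)\,L\,\norm{A(\cdot/L)}.
\]
Comparing with \eqref{eq:Rinf}, we find $a_1(2nL^2)\ge L^{n(1-\nu)-1-o(1)}$ along our sequence. Since $\nu<1$ and $n$ is arbitrary, $a_1$ is not polynomially bounded. By \eqref{eq:dich}, $\gamma(1)>0$.
\end{proof}

The last ingredient is proved in Appendix~\ref{app:A}.
\begin{lemma}\label{lem:large}
For each $p\in(1,2]$, we have $\gamma(p,\sigma)>0$ when $\sigma$ is close enough to $1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dynamo}\,ii)]
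Let $\sigma_c=\sup\{\sigma:\gamma(1,\sigma)=0\}$. A seed $b$ belongs to $L^{6/5}\subset\dot H^{-1}$. By Lemma~\ref{lem:Gamma},
\[
\int\mathsf e\le C\norm b_{\dot H^{-1}}^2+C\sigma^2\int\mathsf e,
\]
with $C$ independent of $\sigma$ and $\tau$. For small $\sigma$ this gives $\E\int_0^\infty\norm{S_tb}^2dt<\infty$, and so $\gamma(1,\sigma)=0$ by part i). Thus $\sigma_c>0$. Lemma~\ref{lem:large} and Proposition~\ref{prop:gap} give $\sigma_c<1$.

For $\sigma>\sigma_c$ we have $\gamma(p)\ge\gamma(1)>0$. For $\sigma\in[\sigma_c/2,\sigma_c)$, \eqref{eq:dich} gives $a_1(t)\le t^C$ uniformly in $\sigma$. This bound extends to $\sigma_c$ by \eqref{eq:chaos} and Fatou's lemma. Hence $\gamma(1)=0$ for $\sigma\le\sigma_c$. By Proposition~\ref{prop:gap} and continuity in $p$, we then have $\gamma(p)=0$ on $[1,5/4]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}
\subsection{Below the threshold}
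Fix $p\in(5/4,2]$, and $\vartheta\in(0,\frac12)$ with $\vartheta<2-5/(2p)$. For a progressively measurable $\C^3$-valued field $F$, let $\norm F_{n,x}$ be its $L^2$ norm on the cell $[n,n+1]\times(x+[0,1]^3)$. Put
\[
[F]_n^p=\sum_{x\in\Z^3}\E\norm F_{n,x}^p\ \ge\ \E\Bigl(\int_n^{n+1}\norm{F_t}^2dt\Bigr)^{p/2}.
\]
Let $\XX$ be the Banach space of those $F$ for which $[F]_n$ is finite and tends to zero, with norm $\sup_n[F]_n$. For $0\le\mu\le1$ define
\[
\KK_\mu F(t)=\int_0^te^{-\mu(t-s)}e^{(t-s)\Delta}\curl(dW_s\times F_s).
\]

\begin{lemma}\label{lem:K}
The operator $\KK_\mu$ is bounded on $\XX$, and $\norm{\KK_\mu-\KK_0}\le C\mu^\vartheta$.
\end{lemma}
\begin{proof}
Apply BDG in the $L^2$ space of the cell $(n,x)$. For $s\le n-1$, use the pointwise bound on the gradient of the heat kernel and the last inequality in \eqref{eq:cov}. For $s>n-1$, use $\sum_j|w_j|^2=6$ and the energy estimate $\int_0^2\norm{\theta\curl e^{r\Delta}v}^2dr\le C\norm{\theta v}^2$, with $\theta=e^{-\jb{\cdot-x}}$. Since $p\le2$, we get
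\[
\E\norm{\KK_\mu F}_{n,x}^p\le C\,\E\Bigl(\sum_{m\le n}\sum_y\kappa_{n-m}(x-y)^2\norm F_{m,y}^2\Bigr)^{p/2}\le C\sum_{m\le n}\sum_y\kappa_{n-m}(x-y)^p\,\E\norm F_{m,y}^p.
\]
Here $\kappa_0(x)=\kappa_1(x)=e^{-|x|}$, and $\kappa_j(x)=j^{-2}e^{-c|x|^2/j}$ for $j\ge2$. For $\KK_\mu-\KK_0$, the weight $\kappa_j$ gains a factor $(\mu(j+1))^\vartheta$. Finally $\sum_x\kappa_j(x)^p\le C(j+1)^{3/2-2p}$, which is summable in $j$ even after multiplication by $(j+1)^{p\vartheta}$.
\end{proof}

\begin{lemma}\label{lem:resolvent}
If $\gamma(p,\sigma_1)=0$, then $I-\sigma\KK_0$ is invertible on $\XX$ for all $\sigma\in[0,\sigma_1)$.
\end{lemma}
\begin{proof}
Suppose not, and let $\sigma_0\in(0,\sigma_1)$ be the first point where invertibility fails. By \eqref{eq:dich}, \eqref{eq:chaos} and \ref{T2}, there is $d>0$ such that, on the complex disc $|z-\sigma_0|\le4d$, the quantity $a_p(t)$ built from $S^{(z)}$ is at most $t^C$.

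\emph{Step 1.} We show that on this disc, for $0<\mu\le1$,
\begin{equation}\label{eq:res}
R_\mu(z)=(I-z\KK_\mu)^{-1}\ \text{ exists and }\ \norm{R_\mu(z)}\le C\mu^{-C_1}.
\end{equation}
The equation $(I-z\KK_\mu)(F+e^{-\mu t}v)=F$ is equivalent to
\[
dv=\Delta v\,dt+z\curl\bigl(dW\times(v+e^{\mu t}F)\bigr),\qquad v_0=0.
\]
By Lemma~\ref{lem:energy} and localization it has a unique solution, namely $v=\sum_mv^m$ with $v^m=\curl A^m$, where
\[
dA^m=\Delta A^m\,dt+z\sum_j\bigl(\tilde\LL_jA^m+\mathbf 1_{[m,m+1]}(t)\,e^{\mu t}\,w_j\times F\bigr)d\beta^j,\qquad A^m_0=0.
\]
Apply Lemma~\ref{lem:energy} on $[m,m+3]$ with $\theta=e^{-\jb{\cdot-x}}$, cutting off the source at a stopping time. Then use Lenglart's inequality and sum over $x\in\Z^3$. This gives
\[
\max_{m\le n\le m+2}[v^m]_n+\norm{A^m_{m+1}}_{L^p(\Omega\times\R^3)}\le Ce^{\mu m}[F]_m.
\]
For $n\ge m+3$ we have $v^m_{n-1}=S^{(z)}_{m+1,n-1}\curl A^m_{m+1}$. By \eqref{eq:smooth}, independence and Young's inequality,
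\[
[v^m]_n\le C\norm{v^m_{n-1}}_{L^p(\Omega\times\R^3)}\le(n-m)^Ce^{\mu m}[F]_m.
\]
Hence $[e^{-\mu t}v]_n\le\sum_{m\le n}(2+n-m)^Ce^{-\mu(n-m)}[F]_m$, which proves \eqref{eq:res}.

\emph{Step 2.} For $0<\delta<d$, put $z(w)=\sigma_0-\delta-d+\frac d2(w+w^{-1})$. This function maps the annulus $1\le|w|\le2$ into the disc, and the unit circle onto a compact interval in $(0,\sigma_0)$. On that interval $R_\mu$ stays bounded as $\mu\to0$, by Lemma~\ref{lem:K} and the choice of $\sigma_0$. Moreover $\sigma_0=z(w_\delta)$, where $w_\delta\downarrow1$ as $\delta\to0$. Hadamard's three-circles theorem gives, for small $\delta$ and then small $\mu$,
\[
\norm{R_\mu(\sigma_0)}\le C_\delta\,\mu^{-C_1\log_2w_\delta}.
\]
Choose $\delta$ so that $C_1\log_2w_\delta<\vartheta$. Then $\norm{R_\mu(\sigma_0)}\,\norm{\KK_\mu-\KK_0}\to0$ as $\mu\to0$. So $I-\sigma_0\KK_0$ is invertible, a contradiction.
\end{proof}

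\begin{proof}[Proof of Theorem~\ref{thm:limit}\,i)]
Choose $\sigma_1\in(\sigma,\sigma_c)$ with $\sigma_1^2(p-1)\le\sigma_c^2/4$. Since $\gamma(5/4,\sigma_c)=0$, hypercontractivity gives $\gamma(p,\sigma_1)=0$. Thus Lemma~\ref{lem:resolvent} applies.

We use the variables \eqref{eq:scaling}. The field $F_t=e^{t\Delta}B_0$ is bounded by $Ce^{t\Delta}\jb{\cdot/L}^{-3}$, and this majorant varies by a bounded factor on each cell. Therefore $F\in\XX$ and $\norm F_\XX\le CL^{3/p}$. By uniqueness, $B=(I-\sigma\KK_0)^{-1}F$, so
\[
B\in\XX,\qquad\norm B_\XX\le CL^{3/p}.
\]
For $t\in[n+1,n+2]$, Lemma~\ref{lem:energy} gives $\E\norm{B_t}^p\le C[B]_n^p$. With $L=1$ this proves the decay in time.

Next, $B-F=\sigma\KK_0B$, and
\[
\norm{B^\eps_t-\overline B_t}_{H^{-5/2}}^2=cL^{-3}\int\jb{Lk}^{-5}\,|\hat B_{L^2t}(k)-\hat F_{L^2t}(k)|^2dk.
\]
Since $q$ is bounded and integrable, \eqref{eq:Gamma} yields $\int\jb{Lk}^{-5}\Gamma_k(f)\,dk\le CL^{-5}(\log L)\norm f^2$. By \ref{T1},
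\[
\E\sup_{t\le T}\norm{B^\eps_t-\overline B_t}_{H^{-5/2}}^p\le C(L^{-8}\log L)^{p/2}\sum_{n\le TL^2}[B]_n^p\le CL^{5-4p}(\log L)^{p/2}.\qedhere
\]
\end{proof}

\subsection{Above the threshold}
From now on $p=1$ and $\gamma=\gamma(1)>0$. For $\varphi\in C_c^\infty(\R^3)$ write $\varphi^L=L^{-3}\varphi(\cdot/L)$.

\begin{lemma}\label{lem:burst}
Fix $\varphi$ and $c_0,C_0>0$. Put $t=6\gamma^{-1}\log L$ and $M=L^{9/2}$. If $L$ is large, every divergence free $f$ with
\[
\norm f\le M,\qquad|\varphi^L*f(0)|\ge c_0,\qquad\sup|\nabla\varphi^L*f|\le C_0/L
\]
satisfies $\PP(\sup_{s\le t}\norm{S_sf}\ge M)\ge L^{-8/5}$.
\end{lemma}
\begin{proof}
Let $\bar f=\varphi^L*f$. Then $\norm{\bar f-\bar f(0)}_*\le C/L$. By homogeneity, isotropy and \eqref{eq:up1},
\begin{equation}\label{eq:feed}
\int|\varphi^L(-x)|\,\E|S_tf(x)|\,dx\ge\E|S_t\bar f(0)|\ge c_0\,\E|S_te_3(0)|-\frac{t^Ca(t)}L\ge L^{6-o(1)}.
\end{equation}
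Let $\tau_x$ be the first time $s$ at which $\norm{S_sf}_{L^2(D(x,t^2))}=2M$. Apply the strong Markov property at $\tau_x\wedge(t-1)$, followed by the first inequality in \eqref{eq:up1}. We get
\[
\E|S_tf(x)|\le Ct^2M\bigl(a(t)\,\PP(\tau_x\le t)+1\bigr).
\]
Since $a(t)=L^{6+o(1)}$, comparison with \eqref{eq:feed} gives $\int_{D_{CL}}\PP(\tau_x\le t)\,dx\ge L^{3-o(1)}/M$. Hence, for some translate $\Lambda$ of $4t^2\Z^3$,
\[
\sum_{x\in\Lambda\cap D_{CL}}\PP(\tau_x\le t)\ge L^{-3/2-o(1)}.
\]
For $x\in\Lambda\cap D_{CL}$, the events
\[
\mathcal A_x=\Bigl\{\sup_{s\le t}\norm{S_s^{D(x,2t^2)}f}_{L^2(D(x,t^2))}\ge\tfrac32M\Bigr\}
\]
are independent. By \eqref{eq:loc}, outside an event of probability $e^{-ct^2}$, the inequality $\tau_x\le t$ implies $\mathcal A_x$, and $\mathcal A_x$ implies $\sup_{s\le t}\norm{S_sf}\ge M$, for all these $x$. The probability in the statement is therefore at least $1-\exp(-L^{-3/2-o(1)})-e^{-ct^2}$.
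\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}\,ii)]
It suffices to consider $s\ge5/2$. Fix $A>\norm b_{H^{-s}}$, and choose $\varphi$ with $2c_0:=|\varphi*b(0)|>0$. In the variables \eqref{eq:scaling}, let $\tau_1,\tau_2,\tau_3$ be the first times $r$ at which, respectively,
\[
\norm{B_r(L\,\cdot)}_{H^{-s}}\ge A,\qquad|\varphi^L*B_r(0)|\le c_0,\qquad\norm{B_r}\ge L^{9/2}.
\]
Let $\tau=\tau_1\wedge\tau_2\wedge\tau_3\wedge L^{7/4}$. Before $\tau$, the field satisfies the hypotheses of Lemma~\ref{lem:burst}, with $C_0=CA$. Apply the lemma on consecutive intervals of length $6\gamma^{-1}\log L$. Since $7/4>8/5$, we obtain
\begin{equation}\label{eq:exit}
\PP(\tau<L^{7/4})\longrightarrow1.
\end{equation}

Let $I=\E\int_0^\tau\norm{B_r}^2dr$. Put $\lambda_L=\log L$ if $s=5/2$, and $\lambda_L=1$ otherwise. We claim that
\begin{equation}\label{eq:hidden}
\E\norm{B_\tau}^2+I\le CL^8/\lambda_L.
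\end{equation}
By It\^o's formula and \eqref{eq:cov},
\begin{equation}\label{eq:L2}
\E\norm{B_\tau}^2+2(1-\sigma^2)\,\E\int_0^\tau\norm{\nabla B_r}^2dr\le CL^3+CI.
\end{equation}
With $\mathsf e$ as in Lemma~\ref{lem:Gamma}, this gives $\int_{|k|>K}\mathsf e\le CK^{-2}(L^3+I)$. By \eqref{eq:balance} and the upper bound in \eqref{eq:Gamma}, every set $Z$ satisfies
\[
\int_Z\mathsf e\le C\norm{B_0}_{\dot H^{-1}}^2+C|Z|I\le CL^5+C|Z|I.
\]
Take $K$ large, and let $Z$ be a neighbourhood of small measure of the zeros of $q$ in $\overline{D_K}$. Absorbing the terms in $I$, we find a compact set $\mathcal G\subset\{q>0\}$, independent of $L$, with
\[
I\le CL^5+C\int_{\mathcal G}\mathsf e.
\]
Now integrate \eqref{eq:balance} against the radial weight $w(k)=\jb{Lk}^{-2s}\mathbf 1_{\{|k|\le L^{-7/8}\}}$. The left side is at most $CA^2L^3$, because $\tau\le\tau_1\wedge L^{7/4}$. By the lower bound in \eqref{eq:Gamma}, for large $L$ the right side is at least
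\[
c\int w(k)|k|^2dk\int_{\mathcal G}\mathsf e\ \ge\ cL^{-5}\lambda_L\int_{\mathcal G}\mathsf e.
\]
This bounds $I$, and \eqref{eq:hidden} follows from \eqref{eq:L2}.

By \eqref{eq:hidden}, $\PP(\tau=\tau_3)\le C/L$. In view of \eqref{eq:exit}, we have $\tau_1\wedge\tau_2\le L^{7/4}$ with probability tending to one. At either of these two times, the rescaled field is at distance at least $c>0$ from $b$ in $H^{-s}$. Since $L^{7/4}/L^2=\eps^{1/4}$, this is the second assertion. It rules out equicontinuity at time zero, and hence tightness.

Finally let $s=5/2$. The process $\varphi^L*B_r(0)$ starts with modulus $2c_0$. Up to time $\tau$, its drift contributes at most $CAL^{-1/4}$. Its martingale part has second moment at most $CL^{-8}I\le C/\log L$, by \eqref{eq:cov} and \eqref{eq:hidden}. Hence $\PP(\tau=\tau_2)\to0$, and so $\PP(\tau_1\le L^{7/4})\to1$. As $A$ is arbitrary, the first assertion follows.
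\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:large}}\label{app:A}
We follow wave packets along the flow, in the spirit of \cite{CFKV}. Let $m$ be a smooth radial function with $0\le m\le1$, supported in $\{1\le|k|\le4\}$ and equal to one on $\{2\le|k|\le3\}$. Let $\Pi_K$ be the Fourier multiplier $m(\cdot/K)$, and let $\kappa$ be the $L^1$ norm of its kernel. Let $\mathcal H_K$ be the space of divergence free $L^2$ fields with spectrum in $\{K\le|k|\le4K\}$. It suffices to find $T$ and $K$ such that, for $\sigma$ close to one,
\begin{equation}\label{eq:goal}
\Lp{\norm{\Pi_KS_Tf}}\ge2\kappa\norm f\qquad\text{for all }f\in\mathcal H_K.
\end{equation}
Indeed, $N_t(f)=\Lp{\norm{S_tf}}$ is a translation invariant seminorm, so $N_t(\Pi_Kf)\le\kappa N_t(f)$. The Markov property and induction give $N_{nT}(f)\ge2^n\norm f$ on $\mathcal H_K$. Taking $f$ in the Schwartz class, \eqref{eq:seed} then yields $\gamma(p)>0$.

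\emph{Step 1: one trajectory.} Let $\Phi$ be the volume preserving stochastic flow of $W$ at time $T$, and let $J_x=D\Phi(x)$. The derivatives of $\Phi$ and the matrix $J_x^{-1}$ have moments of all orders, and $\E|\Phi(y)-\Phi(0)|^{-r}\le C_r|y|^{-r}$ for all $r>0$ \cite[Chapter 4]{Kun}. Along a trajectory, the Jacobian solves $dJ=dG\,J$ for a matrix Brownian motion $G$. Isotropy and incompressibility force
\[
d[G_{ij},G_{kl}]=\lambda(4\delta_{ik}\delta_{jl}-\delta_{ij}\delta_{kl}-\delta_{il}\delta_{jk})\,dt,\qquad\lambda>0.
\]
Let $v\perp k$ be real vectors with $|v|=1$ and $1\le|k|\le4$. The vectors $Jv$ and $J^{-\top}k$ remain orthogonal. By It\^o's formula, $(X,Y)=(\log|Jv|,\log|J^{-\top}k|)$ is a Brownian motion with drift $(3\lambda,3\lambda)$, variances $2\lambda$ and covariance $\lambda$ per unit time. Thus $X-Y/2$ is independent of $Y$, and has drift and variance $3\lambda/2$. Restricting to $\log2\le Y_T\le\log3$, we get
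\[
\Xi(k,v):=\E\bigl[m(J_0^{-\top}k)^p|J_0v|^p\bigr]\ge\frac c{\sqrt T}\,e^{\lambda T(\frac32p+\frac34p^2-\frac94)}=\frac c{\sqrt T}\,e^{\frac34\lambda T(p-1)(p+3)}.
\]
For complex $v$, the same bound follows from its real or imaginary part. Fix $T$ so that the continuous function $\Xi$ exceeds $(4\kappa)^p$ on the compact set
\[
\mathcal C=\{(k,v)\in\R^3\times\C^3:1\le|k|\le4,\ |v|=1,\ k\cdot v=0\}.
\]

\emph{Step 2: the ideal equation.} For $\sigma=1$ the solution is given by $B^1_T(\Phi(y))=J_yf(y)$. Let $f\in\mathcal H_K$ with $\norm f=1$, and let $n_K$ be the kernel of $\Pi_K^2$. Then $\norm{\Pi_KB^1_T}^2$ is the quadratic form in $f$ with kernel $n_K(\Phi(y)-\Phi(y'))J_y^\top J_{y'}$.

Fix a real $\psi\in C_c^\infty$ with $\norm\psi=1$, and let $\psi_x(y)=K^{3/4}\psi(K^{1/2}(y-x))$. The quantity
\[
Q=(2\pi)^{-3}\iint m(J_x^{-\top}k/K)^2\,|J_x\widehat{\psi_xf}(k)|^2\,dk\,dx
\]
is the quadratic form with kernel $\int\psi_x(y)\psi_x(y')\,n_K(J_x(y-y'))J_x^\top J_x\,dx$. By homogeneity, the expected modulus of the difference of the two kernels has the form $K^3d_K(K(y-y'))$. Smoothness of the flow and the moment bounds above show that $d_K\to0$ pointwise and that $d_K\le C\jb\cdot^{-4}$. Hence
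\[
\E\bigl|\,\norm{\Pi_KB^1_T}^2-Q\,\bigr|\le\norm{d_K}_{L^1}\longrightarrow0,\qquad\text{uniformly in }f.
\]

The measure $(2\pi)^{-3}|\widehat{\psi_xf}(k)|^2dk\,dx$ is a probability measure. Let $\pi_f$ be its image under the map $(x,k)\mapsto(k/K,\widehat{\psi_xf}(k)/|\widehat{\psi_xf}(k)|)$. By concavity, $\E Q^{p/2}\ge\int\Xi\,d\pi_f$. Moreover $\pi_f$ concentrates near $\mathcal C$ as $K\to\infty$, uniformly in $f$. Indeed, multiplication by $\psi_x$ spreads frequencies on the scale $K^{1/2}$, and $\int\norm{\operatorname{div}(\psi_xf)}^2dx\le CK$. We can therefore fix $K$ so that $\Lp{\norm{\Pi_KB^1_T}}\ge3\kappa$ for all such $f$.

\emph{Step 3: small resistivity.} Let $u_t=S_tf-B^1_t$. Its noise coefficient is $\sigma\LL_ju-(1-\sigma)\LL_jB^1$. By It\^o's formula, convexity of the square and \eqref{eq:cov},
\[
\frac d{dt}\E\norm{u_t}^2\le C\,\E\norm{u_t}^2+C(1-\sigma)\,\E\norm{B^1_t}^2_{H^1}.
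\]
The moment bounds for the flow give $\E\norm{B^1_t}^2_{H^1}\le C_TK^2$ on $[0,T]$. Hence $\E\norm{u_T}^2\le C_TK^2(1-\sigma)$, and \eqref{eq:goal} holds for $\sigma$ close to one.\qed

\section{Some physical remarks}\label{app:B}
Mirror symmetry excludes an alpha-term from \eqref{eq:mean}. A helicity of relative size $\eps$ restores it, with any prescribed strength, throughout the subcritical range. Let $h\in\R$, and put $\Omega_0=\sum_j|\curl w_j|^2$, which is a positive constant.

\begin{proposition}
Replace $W$ by $W+\eps h\curl W$ in \eqref{eq:intro}. If $\sigma<\sigma_c$, the error estimate of Theorem~\ref{thm:limit}\,i) holds for all small $\eps$, with $\overline B$ the solution of
\[
\partial_t\overline B=(\eta+\eta_T)\Delta\overline B+\alpha\curl\overline B,\qquad\overline B_0=b,\qquad\alpha=-\tfrac13\eta_Th\,\Omega_0.
\]
\end{proposition}
\begin{proof}
The new modes $w_j'=w_j+\eps h\curl w_j$ satisfy
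\[
\sum_jw_j'\otimes w_j'=(2+\tfrac13\eps^2h^2\Omega_0)I,\qquad\sum_j(w_j')^l\,\partial_m(w_j')^i=\tfrac13\eps h\,\Omega_0\,\epsilon_{lmi},
\]
where $\epsilon_{lmi}$ is the alternating symbol. In the variables \eqref{eq:scaling}, the It\^o drift is therefore $(1+O(\eps^2))\Delta+\eps\alpha\curl$. Let $\KK^\eps$ be the analogue of $\KK_0$ for this drift and this noise, on the time interval $[0,T\eps^{-2}]$.

The derivatives of order $n$ of the heat kernel are bounded by $C^{n+1}\sqrt{n!}\,t^{-(3+n)/2}e^{-c|x|^2/t}$. Expand $\exp(\eps\alpha t\curl)$ in its power series. The proof of Lemma~\ref{lem:K} then applies to $\KK^\eps-\KK_0$, with $\kappa_j$ multiplied by $C\eps\sqrt{j+1}\le C(\eps^2(j+1))^\vartheta$. For $j\le1$ one uses the energy estimate for the difference of the two semigroups. Thus $\norm{\KK^\eps-\KK_0}\le C\eps^{2\vartheta}$.

By uniqueness, the restriction of $(I-\sigma\KK_0)^{-1}F$ to an initial time interval depends only on the restriction of $F$. Hence $I-\sigma\KK^\eps$ is invertible on $[0,T\eps^{-2}]$, uniformly for small $\eps$. The rest of the proof of Theorem~\ref{thm:limit}\,i) is unchanged, since in macroscopic variables the semigroup is a contraction up to a factor $e^{Ct}$. The correction to the diffusivity changes $\overline B$ by $O(\eps^2)$ in $H^{-2}$.
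\end{proof}

For $\alpha\ne0$ the limit equation has growing modes, at wave numbers $0<|k|<|\alpha|/(\eta+\eta_T)$. The mean-field alpha-dynamo thus describes individual realizations, on every finite time interval, for all $\Rm<\Rm_c$.

\end{document}
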